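\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\ddd}{\mathrm{d}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mfc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent\textbf{Proof.}}
{\hspace*{\stretch{1}}$\blacksquare$\par\medskip}
\numberwithin{equation}{section}

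\begin{document}
\begin{center}
\Large{\textbf{Eigenvector entropy, level compressibility
and the action-angle duality of the
Ruijsenaars--Schneider random matrices}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We prove the relation $D_1+\chi=1$, conjectured by Bogomolny and
Giraud, between the information dimension of the eigenvectors and
the scale-averaged level compressibility. It holds for all random
unitary matrices with independent uniform diagonal phases, and at
each energy for Hermitian matrices with diagonal Cauchy disorder.
Using the action-angle duality of the compactified
Ruijsenaars--Schneider model with coupling $0<a<1$, we then show
that its Lax matrix at a random point of the phase space has
$D_1=a(2-a)$, and that the limit of infinitely many particles has
purely singular continuous spectrum.
\end{abstract}

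\section{Introduction}

The eigenvalues of the Lax matrices of the
Calogero--Moser--Sutherland and the Ruijsenaars--Schneider (RS)
models are the particle positions of a second integrable model, and
the passage between the two sets of variables is canonical. This
\emph{action-angle duality} was found by Ruijsenaars
\cite{Ru88,Ru95} for the $A_n$ root system, and Pusztai \cite{Pu}
carried it over to $C_n$. At the end of his paper Pusztai draws
attention to an application due to Bogomolny, Giraud and Schmit
\cite{BGS09,BGS11}. If the Lax matrix is evaluated at a random
point of the phase space, then the duality gives the joint law of
its eigenvalues, and their statistics is of the intermediate kind
seen at the Anderson transition. The other signature of that
transition is the fractal structure of the eigenvectors. On this
the duality gives no direct information, since the diagonalizing
matrix is left implicit in its construction. Our aim is to show
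that the mean entropy of the eigenvectors is nevertheless
determined by the law of the eigenvalues, in a class of ensembles
much larger than the integrable ones.

We begin by recalling the compactified RS model. Let
$\bT=\bR/2\pi\bZ$ and $\alpha=2\pi a/N$, where the coupling
$a\in(0,N)$ is not an integer. Call $q\in\bT^N$ \emph{generic} if
the $2N$ points $q_j$, $q_j+\alpha$ are distinct, and let $\mfc$ be
the set of generic $q$ for which the points of the two kinds
alternate on the circle. Up to a null set and the labeling of the
particles, the phase space is $\cP=\mfc\times\bT^N$. The Lax matrix
is the unitary matrix
\be
M(q,p)=e^{\ri P}V(q),\qquad P=\diag(p_1,\ldots,p_N),\qquad
V_{jk}(q)=\frac{(A_jB_k)^{1/2}}{\sin\frac{q_j+\alpha-q_k}{2}},
\label{Lax}
\ee
where
\be
A_j=\frac{\prod_{s}\sin\frac{q_j+\alpha-q_s}{2}}
{\prod_{s\neq j}\sin\frac{q_j-q_s}{2}},\qquad
B_k=\frac{\prod_{s}\sin\frac{q_s+\alpha-q_k}{2}}
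{\prod_{s\neq k}\sin\frac{q_s-q_k}{2}},
\label{AB}
\ee
and the Hamiltonian is $\re\tr M$. By the \emph{RS ensemble} we
mean the matrix (\ref{Lax}) under the normalized Liouville measure
$\ddd q\,\ddd p$.

The entropy of a unit vector $\psi\in\mathbb{C}^N$ is
\be
S(\psi)=-\sum_{j=1}^N|\psi(j)|^2\ln|\psi(j)|^2 .
\ee
If $\bar S$ is the mean entropy of the eigenvectors of an ensemble,
then $D_1=\lim\bar S/\ln N$ is its \emph{information dimension}.
(On a $d$-dimensional lattice this number is usually written
$D_1/d$.) The \emph{level compressibility} $\chi$ is the slope of
the variance of the number of eigenvalues in a mesoscopic interval,
as a function of the mean number. Localized systems have
$(D_1,\chi)=(0,1)$, the Wigner--Dyson ensembles have
$(D_1,\chi)=(1,0)$, and at criticality both numbers are expected to
lie in between. Chalker, Kravtsov and Lerner \cite{CKL} proposed a
relation between $\chi$ and another fractal dimension, which turned
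out to hold only for weak multifractality (see \cite{EM}).
Bogomolny and Giraud \cite{BG} then conjectured that critical
ensembles obey
\be
D_1+\chi=1 .
\label{conj}
\ee
Their evidence was perturbative and numerical, with the RS matrices
as a principal example. Further numerical support, including
Anderson transitions, is given in \cite{JHKAV}. We know of no
earlier proof of (\ref{conj}), nor of a rigorous computation of a
non-trivial fractal dimension in any of these ensembles. The
closest rigorous results known to us concern the
Rosenzweig--Porter model \cite{vSW} and the \v{S}eba billiard
\cite{KU}.

Our first result applies to $M=e^{\ri P}V$ with independent uniform
phases $p_j$ and an \emph{arbitrary} unitary $V$. If $z_k$ are the
eigenvalues and $K(n)=N^{-1}\bE|\tr M^n|^2$ is the form factor, we
show that
\be
\bar S=\frac1N\,\bE\ln\prod_{k\neq l}|z_k-z_l|
\qquad\text{and}\qquad
\Big|\bar S+\sum_{n=1}^N\frac{K(n)}{n}-\ln N\Big|\leq4 .
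\label{main}
\ee
The compressibility is the height of the plateau of $K(n)$ for
$1\ll n\ll N$. Hence (\ref{conj}) holds whenever there is such a
plateau, and more generally with $\chi$ defined as the logarithmic
mean of $K$. Besides the RS matrices, this covers the
Chalker--Coddington model of the quantum Hall transition \cite{CC}.
Our second result is the analog of the inequality in (\ref{main}),
at any fixed energy, for Hermitian matrices with diagonal Cauchy
disorder. It covers the Anderson model with Cauchy potential in
every dimension. Finally, the action-angle duality allows us to
evaluate (\ref{main}) for the RS ensemble, with the result
\be
\bar S=a(2-a)\ln N+O(1)\qquad(0<a<1).
\label{RSvalue}
\ee

The paper is organized as follows. Section 2 collects some standard
facts. Section 3 treats the unitary ensembles, and (\ref{main}) is
the content of theorems \ref{T:disc} and \ref{T:unitary}. Section 4
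treats the Hermitian ensembles, the result being theorem
\ref{T:Hermitian}. In section 5 we prove (\ref{RSvalue}) as a
special case of theorem \ref{T:RS}, and in theorem \ref{T:sc} we
show that the infinite RS matrix has neither point nor absolutely
continuous spectrum. That section closes with the questions that we
leave open. An appendix contains the identities for Cauchy matrices
that we use.

\section{Preliminaries}

Throughout, $N\geq2$, the standard basis vectors are $e_j$, and
$M^{(j)}$ is the matrix $M$ with its $j$th row and column deleted.
We write $\ln^+t=\max(\ln t,0)$. Let $M$ be a normal matrix with
eigenvalues $z_k$ and orthonormal eigenvectors $\psi_k$. The
numbers $w_{jk}=|\psi_k(j)|^2$ form a doubly stochastic matrix.
Formula (\ref{EEI}) below is classical; see \cite{DPTZ} for its
history.

\begin{lemma}\label{L:entropy}
If $z_k$ is a simple eigenvalue, then
\be
w_{jk}\prod_{l\neq k}(z_k-z_l)=\det(z_k-M^{(j)}),
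\label{EEI}
\ee
and, omitting the terms with $w_{jk}=0$,
\be
S(\psi_k)=\sum_{l\neq k}\ln|z_k-z_l|
-\sum_jw_{jk}\ln|\det(z_k-M^{(j)})| .
\label{entropy}
\ee
\end{lemma}

\begin{proof}
By Cramer's rule
$\det(z-M^{(j)})/\det(z-M)=\sum_lw_{jl}/(z-z_l)$. The residue at
$z_k$ gives (\ref{EEI}). Take the logarithm of its modulus,
multiply by $w_{jk}$ and sum over $j$.
\end{proof}

Suppose that $M=e^{\ri P}V$ with $V$ unitary and
$z_k=e^{\ri\lambda_k}$, or that $M=V+P$ with $V$ Hermitian and
$z_k=\lambda_k$. In both cases first order perturbation theory
gives, for a simple eigenvalue,
\be
\partial\lambda_k/\partial p_j=w_{jk}.
\label{HF}
\ee

\begin{lemma}\label{L:simple}
For each unitary $V$ the spectrum of $e^{\ri P}V$ is simple for
almost all $p$.
\end{lemma}

\begin{proof}
Choose $p$ so that the number of distinct eigenvalues is maximal.
No eigenvalue splits when $p_j$ is varied, so the compression of
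$e_je_j^*$ to each eigenspace is scalar. On an eigenspace of
dimension at least two it would vanish for every $j$, which is
impossible. Thus the discriminant is a non-zero real-analytic
function of $p$.
\end{proof}

We also need the Hoeffding--Efron--Stein decomposition (see
\cite{ES,OD}). Let $p_1,\ldots,p_N$ be independent. Let $\bE_j$
denote integration over $p_j$ alone, and put
$\bE_J=\prod_{j\in J}\bE_j$ and $\Delta_j=1-\bE_j$. A square
integrable function $F(p)$ is the orthogonal sum of the components
$F_I=\prod_{l\in I}\Delta_l\prod_{j\notin I}\bE_jF$, where
$I\subset\{1,\ldots,N\}$. The operator $\bE_J$ fixes $F_I$ if
$I\cap J=\emptyset$ and annihilates it otherwise. With
$F^{[d]}=\sum_{|I|=d}F_I$ we have
\be
\sum_{l=1}^N\|(\Delta_lF)^{[d]}\|_2^2=d\,\|F^{[d]}\|_2^2 .
\label{degree}
\ee
Summation over $d$ gives the Efron--Stein inequality: the variance
of $F$ is at most $\sum_l\|\Delta_lF\|_2^2$.

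\section{The eigenvector entropy of the unitary ensembles}

In this section $M=e^{\ri P}V$, where the numbers
$u_j=e^{\ri p_j}$ are independent and uniform on the unit circle,
and $\bar S=N^{-1}\bE\sum_kS(\psi_k)$. The unitary matrix $V$ may
be random, provided it is independent of $p$. Our statements are
preserved by averaging over $V$, so in the proofs we keep $V$ fixed.

\subsection{Entropy and the discriminant}

Let $|z|<1$. The determinant of $1-zM$ is an affine function of
$u_j$. Its value at $u_j=0$ is $\det(1-zM^{(j)})$, which is not
zero because $M^{(j)}$ is a contraction. Therefore
\be
\det(1-zM)=\det(1-zM^{(j)})\,(1-u_j\Theta_j(z)),
\label{Theta}
\ee
where $\Theta_j$ is holomorphic in the disc and does not depend on
$u_j$. Let $\mu_j=\sum_kw_{jk}\delta_{z_k}$ be the spectral measure
of $e_j$, and let $G(z)=(1-zM)^{-1}$. Cramer's rule yields
\be
G_{jj}(z)=\int\frac{\ddd\mu_j(\zeta)}{1-z\zeta}
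=\frac{1}{1-u_j\Theta_j(z)} .
\label{Gjj}
\ee
The real part of the integral exceeds $1/2$, so $|\Theta_j|<1$.
Since $\Theta_j(0)=0$, the Schwarz lemma gives
$|\Theta_j(z)|\leq|z|$. Averaging (\ref{Gjj}) over $u_j$ we get
$\bE_jG_{jj}(z)=1$, and so
\be
\bE_j\mu_j=\text{the normalized arc length measure}.
\label{averaging}
\ee
This is Aleksandrov's disintegration theorem (see \cite{CMR}), the
unitary form of spectral averaging \cite{SW}.

\begin{theorem}\label{T:disc}
The mean total entropy of the eigenvectors equals the mean
logarithm of the modulus of the discriminant:
\be
\bE\sum_{k=1}^NS(\psi_k)=\bE\sum_{k\neq l}\ln|z_k-z_l| .
\ee
\end{theorem}

\begin{proof}
By lemmas \ref{L:entropy} and \ref{L:simple}, almost surely
\be
\sum_{k\neq l}\ln|z_k-z_l|-\sum_kS(\psi_k)
=\sum_j\int\ln|\det(\zeta-M^{(j)})|\,\ddd\mu_j(\zeta).
\label{difference}
\ee
The $j$th integrand does not depend on $u_j$. It is the logarithm
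of the modulus of a monic polynomial with all roots in the closed
unit disc, so by Jensen's formula its mean over the circle is zero.
It is also at most $N\ln2$, so its $L^1$ norm is bounded uniformly
in $p$. By (\ref{averaging}), each term on the right of
(\ref{difference}) is integrable and has expectation zero.
\end{proof}

\subsection{Entropy and the form factor}

To separate the contributions of the different scales, we introduce
the Poisson kernels $\Pi_k(z)=(1-|z|^2)/|1-zz_k|^2$ and the local
density of states
\be
\rho_j(z)=\sum_kw_{jk}\Pi_k(z)=2\re G_{jj}(z)-1
=\frac{1-|\Theta_j(z)|^2}{|1-u_j\Theta_j(z)|^2}.
\label{rho}
\ee
As a function of $u_j$ this is again a Poisson kernel, whence
\be
\bE_j(\rho_j\ln\rho_j)=-\bE_j\ln\rho_j=-\ln(1-|\Theta_j|^2).
\label{symmetry}
\ee
The first equality is an instance of a known symmetry of the local
density of states \cite{MFME}. The next proposition expresses the
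common value through the eigenvalues.

\begin{proposition}\label{P:scale}
For $|z|=r<1$ we have
\be
\frac1N\sum_{j=1}^N\bE\big(\rho_j(z)\ln\rho_j(z)\big)
=\sum_{n=1}^\infty\frac{K(n)}{n}\,r^{2n}
\label{scale}
\ee
and
\be
\sum_{n=1}^\infty K(n)\,r^{2n}\leq\frac{r^2}{1-r^2}.
\label{Kbound}
\ee
\end{proposition}

\begin{proof}
Consider $\Phi=\ln\det(1-zM)=-\sum_nz^n\tr(M^n)/n$ as a power
series in $u_1,\ldots,u_N$. By (\ref{Theta}) it is the sum of
$-\sum_m(u_j\Theta_j)^m/m$ and a function independent of $u_j$.
Thus
\be
\bE_j\Big(\overline\Phi\,u_j\frac{\partial\Phi}{\partial u_j}\Big)
=\sum_{m=1}^\infty\frac{|\Theta_j|^{2m}}{m}=-\ln(1-|\Theta_j|^2).
\ee
On the other hand, $\tr M^n$ is a homogeneous polynomial of degree
$n$ in the $u_j$. Euler's relation and the orthogonality of
different degrees give
\be
\sum_j\bE\Big(\overline\Phi\,u_j\frac{\partial\Phi}{\partial u_j}\Big)
=\sum_{n=1}^\infty\frac{r^{2n}}{n}\,\bE|\tr M^n|^2 .
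\ee
Together with (\ref{symmetry}) this proves (\ref{scale}). Now take
$z=r$ and apply $\frac r2\frac{\ddd}{\ddd r}$ to (\ref{scale}). The
right hand side becomes the sum in (\ref{Kbound}). The left hand
side becomes an average of the quantities
$r\re(\overline\Theta_j\Theta_j')/(1-|\Theta_j|^2)$, which are at
most $r^2/(1-r^2)$ by the Schwarz--Pick lemma.
\end{proof}

Choosing $r^2=1-1/m$ in (\ref{Kbound}), we also obtain
\be
\sum_{n=1}^mK(n)\leq em\qquad(m\geq2).
\label{Ksum}
\ee

\begin{theorem}\label{T:unitary}
For every $N$ and $V$,
\be
\Big|\bar S+\sum_{n=1}^N\frac{K(n)}{n}-\ln N\Big|\leq4 .
\label{unitary}
\ee
Consequently, along any sequence of such ensembles, one of the
limits
\be
D_1=\lim_{N\to\infty}\frac{\bar S}{\ln N},\qquad
\chi=\lim_{N\to\infty}\frac{1}{\ln N}\sum_{n=1}^N\frac{K(n)}{n}
\label{limits}
\ee
exists if and only if the other does, and then $D_1+\chi=1$.
\end{theorem}

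\begin{proof}
Let $r^2=1-1/N$, and let $\oint$ denote the mean over the circle
$|z|=r$. Then $\oint\Pi_k=1$ and $\oint\Pi_k\ln\Pi_k=\ln N$. Define
\be
h_j=-\oint\sum_kw_{jk}\Pi_k\ln\frac{w_{jk}\Pi_k}{\rho_j}
=-\sum_kw_{jk}\ln w_{jk}-\ln N+\oint\rho_j\ln\rho_j .
\ee
If $X$ denotes the right hand side of (\ref{scale}), then
$N^{-1}\bE\sum_jh_j=\bar S-\ln N+X$. Clearly $h_j\geq0$. For an
upper bound put $\bar\rho=N^{-1}\sum_k\Pi_k$. By Gibbs' inequality,
$h_j$ does not decrease if the probability vector
$w_{jk}\Pi_k/\rho_j$ under the logarithm is replaced by the
probability vector $\Pi_k/(N\bar\rho)$. Summing over $j$ and using
$\sum_jw_{jk}=1$, we get
$N^{-1}\sum_jh_j\leq\oint\bar\rho\ln\bar\rho$. By Jensen's
inequality, Parseval's formula and (\ref{Kbound}),
\be
\bE\oint\bar\rho\ln\bar\rho\leq\ln\bE\oint\bar\rho^{\,2}
=\ln\Big(1+\frac2N\sum_nK(n)r^{2n}\Big)\leq\ln3 .
\ee
Thus $0\leq\bar S-\ln N+X\leq\ln3$. Finally,
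\be
X-\sum_{n\leq N}\frac{K(n)}{n}
=\sum_{n>N}\frac{K(n)}{n}r^{2n}-\sum_{n\leq N}\frac{K(n)}{n}(1-r^{2n}).
\ee
The first sum on the right lies in $[0,1]$ by (\ref{Kbound}). The
second lies in $[0,e]$ by (\ref{Ksum}) and $1-r^{2n}\leq n/N$.
Since $e+\ln3<4$, the proof is complete.
\end{proof}

If $K(n)$ tends to a constant whenever $n\to\infty$ and $n/N\to0$,
as expected at criticality, then by (\ref{Ksum}) this constant is
the number $\chi$ of (\ref{limits}). Without such scale invariance
the average over the scales is necessary. For instance, the direct
sum of $\sqrt N$ independent Haar unitary matrices of size
$\sqrt N$ has Poisson statistics on the scale of the level spacing,
although $D_1=1/2$.

\section{The eigenvector entropy of the Hermitian ensembles}

Let $H=V+P$, where the $p_j$ are independent with the Cauchy
density $f(p)=1/\pi(1+p^2)$. Any other positive width reduces to
this one by scaling. The Hermitian matrix $V$ is independent of
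$p$, and its entries on and above the diagonal are independent of
one another. In particular, $V$ may be any deterministic Hermitian
matrix. In this section all constants $C$, and those implied by
$O(\cdot)$, are absolute.

\subsection{Conditioning on an eigenvalue}

For $\im z>0$ and $J\subset\{1,\ldots,N\}$, let $G^J$ be the matrix
$(H-z)^{-1}$ with $p_j$ replaced by $-\ri$ for all $j\in J$. The
resolvent is bounded and holomorphic in each $p_j$ in the lower
half-plane, so
\be
\bE_J(H-z)^{-1}=G^J,
\label{Lloyd}
\ee
as observed by Lloyd \cite{Ll}. Hence the mean density of states is
\be
\varrho(E)=N^{-1}\bE\tr f(V-E)\in(0,1/\pi].
\ee

Fix an energy $E\in\bR$. Almost surely each $H^{(j)}-E$ is
invertible, and
\be
\det(H-E)=(p_j-\xi_j)\det(H^{(j)}-E)
\label{xi}
\ee
with a real number $\xi_j$ that does not depend on $p_j$. Let $H_j$
be the matrix $H$ with $p_j$ replaced by $\xi_j$, and put
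\be
\nu_j=f(\xi_j),\qquad\nu=\sum_j\nu_j .
\ee
As $z\to E$ the entry $G^{\{j\}}_{jj}$ is bounded by $1$ and tends
to $1/(-\ri-\xi_j)$ almost surely. Thus
\be
\pi\nu_j=\lim_{z\to E}\im G^{\{j\}}_{jj},\qquad
\bE(\nu\,|\,V)=\tr f(V-E).
\label{nu}
\ee

For fixed $V$, consider the set of $p$ for which $E$ is a simple
eigenvalue of $H$. Let $\psi$ be its unit eigenvector and let
$w_j=|\psi(j)|^2$. By (\ref{HF}) this set is a smooth hypersurface,
given locally by $\lambda(p)=E$. It carries the measure
$\delta(\lambda(p)-E)\prod_jf(p_j)\,\ddd p$. After averaging over
$V$ and normalizing, we obtain the law of $H$ conditioned to have
an eigenvalue at $E$. Its expectation is denoted by
$\langle\,\cdot\,\rangle_E$.

\begin{lemma}\label{L:Palm}
For each $j$ and each non-negative measurable function $F$,
\be
N\varrho(E)\,\langle w_jF(H)\rangle_E=\bE\big(\nu_jF(H_j)\big).
\ee
\end{lemma}

\begin{proof}
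By (\ref{EEI}), $E$ is a simple eigenvalue with $w_j>0$ if and only
if $H^{(j)}-E$ is invertible and $p_j=\xi_j$. On this graph
(\ref{HF}) gives $w_j\,\delta(\lambda(p)-E)=\delta(p_j-\xi_j)$.
Therefore the integral of $w_jF$ against the unnormalized measure
is $\bE(\nu_jF(H_j))$. Taking $F=1$ and summing over $j$, we see
from (\ref{nu}) that the total mass is $N\varrho(E)$.
\end{proof}

Let $n(s)$ be the number of eigenvalues in $(E-s,E+s)$. We define
\be
\bar S(E)=\langle S(\psi)\rangle_E,\qquad
\chi_E(s)=\langle n(s)\rangle_E-\bE\,n(s).
\ee
The second expression is the usual formula for the compressibility
at the scale $s$. For a stationary sequence of levels it is exactly
the derivative of the number variance with respect to the mean
number, for intervals of length $s$.

\subsection{The covariance estimate}

In the unitary case the averaged spectral measure was flat. Here it
has the random density $\nu_j$, which is correlated with the
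characteristic polynomial. The following lemma controls this
correlation.

\begin{lemma}\label{L:cov}
Let $V$ be fixed and let $F(p)$ be square integrable, with
$\|\Delta_lF\|_2\leq1$ for all $l$. Then
$|\Cov(F,\nu)|\leq CN\sqrt{\ln N}$.
\end{lemma}

\begin{proof}
Fix $l$ and a set $J$ that does not contain $l$. Let $\Gamma$ be
the $J\times J$ block of $G^J$, and let $1_J$ be the coordinate
projection. From $\im G^J=(G^J)^*(1_J+\im z)G^J$ we get
$\|\Gamma x\|^2\leq\im(x^*\Gamma x)$ for all $x$, and hence
$\|\Gamma\|\leq1$. The $J\times J$ block of $G^{J\cup\{l\}}$ is a
contraction for the same reason. The two blocks differ by a matrix
of rank at most one, so their traces differ by at most $2$. By
(\ref{Lloyd}) the difference of the traces is
$\sum_{j\in J}\bE_J\Delta_lG^{\{j\}}_{jj}$. Letting $z\to E$ and
using (\ref{nu}), we find that almost surely
\be
\Big|\sum_{j\in J}\bE_J\Delta_l\nu_j\Big|\leq\frac2\pi<1 .
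\label{block}
\ee

Now choose $J$ at random, including each index other than $l$
independently with probability $\eps$. Since $\nu_j$ does not
depend on $p_j$, we have $\Delta_l\nu_l=0$, and the component
$(\Delta_l\nu_j)_I$ vanishes unless $l\in I$ and $j\notin I$. Such
a component occurs in (\ref{block}) precisely when $j\in J$ and
$I\cap J=\emptyset$, which has probability $\eps(1-\eps)^{|I|-1}$.
The average of (\ref{block}) over $J$ therefore gives
\be
\Big\|\eps\sum_{d\geq1}(1-\eps)^{d-1}(\Delta_l\nu)^{[d]}\Big\|_2\leq1 .
\ee
Squaring, summing over $l$ and applying (\ref{degree}), we arrive at
\be
\eps^2\sum_{d\geq1}d\,(1-\eps)^{2d-2}\|\nu^{[d]}\|_2^2\leq N .
\ee
For $\eps=1/2R$ and $d<2R$ we have $(1-\eps)^{d-1}\geq1/e$, so
$\sum_{R\leq d<2R}\|\nu^{[d]}\|_2^2/d\leq4e^2N$. Summation over
$R=1,2,4,\ldots$ yields
$\sum_{d=1}^N\|\nu^{[d]}\|_2^2/d\leq CN\ln N$. On the other hand,
$\sum_dd\,\|F^{[d]}\|_2^2\leq N$ by (\ref{degree}). As
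$\Cov(F,\nu)=\sum_{d\geq1}\bE(F^{[d]}\nu^{[d]})$, the lemma follows
from the Cauchy--Schwarz inequality.
\end{proof}

\begin{theorem}\label{T:Hermitian}
For every $N$, every $V$ as above and every $E\in\bR$,
\be
\varrho(E)\,\Big|\bar S(E)+\int_{1/N}^1\chi_E(s)\,\frac{\ddd s}{s}
-\ln N\Big|\leq C\sqrt{\ln N}.
\label{Hermitian}
\ee
\end{theorem}

\begin{proof}
Put $\varphi(t)=\ln^+(1/|t|)$ and
\be
F=\tr\varphi(H-E)=\int_0^1n(s)\frac{\ddd s}{s},\qquad
L(H)=\tr\ln^+|H-E| .
\ee
From (\ref{xi}) we see that
\be
F=L(H)-\ln|p_j-\xi_j|-\ln|\det(H^{(j)}-E)| .
\label{FL}
\ee
When $p_j$ is changed by $t$, the eigenvalues sweep out
non-overlapping intervals of total length $|t|$. Hence $L$ changes
by at most $2\ln(1+|t|)$. The variance of $\ln|p_j-\xi|$ is bounded
uniformly in $\xi\in\bR$, because for $p_j=\tan t$ and
$\xi=\tan t_0$ we have $p_j-\xi=\sin(t-t_0)/(\cos t\cos t_0)$ with
$t$ uniformly distributed. It follows that
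$\|\Delta_jF\|_2\leq C$ for every $V$, so lemma \ref{L:cov} bounds
the conditional covariance of $F$ and $\nu$ given $V$.

The conditional means of $F$ and $\nu$ are $\tr(\varphi*f)(V-E)$
and $\tr f(V-E)$. The functions $\varphi*f$ and $f$ have bounded
variation, so by interlacing these traces change by $O(1)$ when a
row and the corresponding column of $V$ are deleted. The
Efron--Stein inequality, applied to the independent vectors
$(V_{jk})_{k\geq j}$, shows that both variances are $O(N)$.
Altogether,
\be
\bE(\nu F)=N\varrho(E)\,\bE F+O(N\sqrt{\ln N}).
\label{nuF}
\ee

Under the conditioned law let $F'=\int_0^1(n(s)-1)\,\ddd s/s$,
which is the sum of $\varphi(\lambda_l-E)$ over the other
eigenvalues. Formula (\ref{entropy}) reads
\be
S(\psi)+F'=\sum_jw_j\big(L(H)-\ln|\det(H^{(j)}-E)|\big).
\ee
By (\ref{EEI}) each bracket equals $F'-\ln w_j\geq0$. We apply
lemma \ref{L:Palm} and then (\ref{FL}), obtaining
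\be
N\varrho(E)\langle S(\psi)+F'\rangle_E
=\sum_j\bE\Big(\nu_j\big(F+L(H_j)-L(H)+\ln|p_j-\xi_j|\big)\Big).
\ee
The last three terms in the bracket have $\bE_j$-mean
$O(\ln(2+|\xi_j|))$, and $f(\xi)\ln(2+|\xi|)$ is bounded. So the
right hand side is $\bE(\nu F)+O(N)$. Since
$\bE F-\langle F'\rangle_E=\int_0^1(1-\chi_E(s))\,\ddd s/s$, it
follows from (\ref{nuF}) that
\be
\varrho(E)\,\Big|\bar S(E)-\int_0^1(1-\chi_E(s))\frac{\ddd s}{s}\Big|
\leq C\sqrt{\ln N}.
\ee

It remains to discard the range $s<1/N$. We have
$\bE\,n(s)\leq2Ns/\pi$, and the same bound holds for the minors
$H^{(j)}$. By interlacing, the number of eigenvalues of $H_j$ in
$(E-s,E+s)$ other than $E$ is at most the number of eigenvalues of
$H^{(j)}$ there. As $\nu_j\leq1/\pi$, lemma \ref{L:Palm} gives
$\varrho(E)\langle n(s)-1\rangle_E\leq2Ns/\pi^2$. Thus
$\varrho(E)|1-\chi_E(s)|\leq CNs$, and the range $s<1/N$
contributes $O(1)$.
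\end{proof}

If $N^{-1}\bE\tr V^2$ stays bounded, then $\varrho(E)$ stays away
from zero. Dividing (\ref{Hermitian}) by $\ln N$ we then obtain
$D_1+\chi=1$ at each energy, in the same sense as in theorem
\ref{T:unitary}, with $\chi$ the logarithmic mean of $\chi_E(s)$.
This applies to the Anderson model with Cauchy potential, in
particular at a mobility edge if there is one. It also applies to
the critical power-law banded matrices (see \cite{EM}) after the
addition of diagonal Cauchy disorder of any fixed width.

\section{Action-angle duality and its consequences for the
eigenvectors}

For fixed positions the Lax matrix (\ref{Lax}) belongs to the class
studied in section 3. Let $\bar S(q)$ be its mean eigenvector
entropy, averaged over $p$ only. By theorem \ref{T:disc},
\be
\bar S(q)=\bE\big(\cD(\lambda)\,|\,q\big),\qquad
\cD(\lambda)=\frac1N\sum_{k\neq l}
\ln|e^{\ri\lambda_k}-e^{\ri\lambda_l}| ,
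\label{Sq}
\ee
where $e^{\ri\lambda_k}$ are the eigenvalues. We now use the
duality to evaluate this.

\subsection{The law of the eigenvalues}

The self-duality of the model is due to Ruijsenaars \cite{Ru95} for
$0<a<1$. Its description through pairs of unitary matrices, and its
extension to other couplings, are due to Feh\'er, Klim\v c\'\i k
and Kluck \cite{FK,FKl}. The consequence for the eigenvalues was
drawn in \cite{BGS09,BGS11}. We need only the invariance of the
Liouville measure, and we include a short proof valid for all
non-integer $a$.

\begin{lemma}\label{L:pairs}
Let $q$ be generic and $X=\diag(e^{\ri q_1},\ldots,e^{\ri q_N})$. A
matrix $M$ is unitary and satisfies
\be
\rank(MX-e^{\ri\alpha}XM)=1
\label{rankone}
\ee
if and only if $q\in\mfc$ and $M$ is conjugate by a diagonal
unitary matrix to some $M(q,p)$. The vector $p$ is then unique.
\end{lemma}

\begin{proof}
Let $\cC$ be the Cauchy matrix of the appendix. Condition
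(\ref{rankone}) says that $M=\diag(x)\,\cC\diag(y)$ with non-zero
vectors $x$ and $y$. This matrix is unitary if and only if
$\cC\diag(|y_k|^2)\,\cC^T\diag(|x_j|^2)=1$. By (\ref{inverse}) this
is equivalent to $|x_j|^2|y_k|^2=A_jB_k$ for all $j$ and $k$. By
lemma A1 these equations can be solved precisely when $q\in\mfc$,
and then $M$ differs from $V(q)$ by diagonal unitary factors on the
two sides. Finally, $V_{jj}>0$, so $p_j$ is the argument of
$M_{jj}$.
\end{proof}

\begin{proposition}\label{P:duality}
In the RS ensemble the eigenphases $\lambda_k$, taken in random
order, are uniformly distributed on $\mfc$.
\end{proposition}

\begin{proof}
Fix $q\in\mfc$. The $m$th elementary symmetric function of the
eigenvalues is $\sum_{|I|=m}\det(V_I)\prod_{j\in I}u_j$, and the
principal minors $\det(V_I)$ are non-zero by Cauchy's determinant
formula. These $N$ polynomials in $u$ have the lexicographic
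leading monomials $u_1\cdots u_m$. They are therefore algebraically
independent, and their Jacobian is non-zero almost everywhere on
the torus. In view of (\ref{HF}), $\det(w_{jk})\neq0$ for almost
all $p$. In particular, the open set $\cP^\circ\subset\cP$ on which
$\lambda$ is generic has full measure.

If the pair $(X,M)$ satisfies (\ref{rankone}), then so does the
pair $(M,X^{-1})$. By lemma \ref{L:pairs}, on $\cP^\circ$ we have
$\lambda\in\mfc$, and in a suitable eigenbasis of $M$ the matrix
$X^{-1}$ becomes $M(\lambda,\theta)$ with a unique $\theta$. The
duality map $\cS\colon(q,p)\mapsto(\lambda,\theta)$ is a smooth
self-map of the quotient of $\cP^\circ$ by the permutations of the
labels. Its fourth power is the identity, so it is a
diffeomorphism.

The matrix $M(\lambda,\theta)$ has the eigenphases $-q_j$, and the
squared moduli of the components of its eigenvectors are the same
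numbers $w_{jk}$. Applying (\ref{HF}) on both sides, we get
\be
\Big(\frac{\partial\lambda_k}{\partial p_j}\Big)_q=w_{jk}
=-\Big(\frac{\partial q_j}{\partial\theta_k}\Big)_\lambda .
\ee
Hence $|\ddd q\,\ddd\lambda|$ equals both
$|\det w|\,|\ddd q\,\ddd p|$ and
$|\det w|\,|\ddd\lambda\,\ddd\theta|$. Since $\det w\neq0$ almost
everywhere, $\cS$ preserves the Liouville measure.
\end{proof}

\subsection{The information dimension}

For every coupling, (\ref{Sq}) and proposition \ref{P:duality} show
that the mean entropy of the RS ensemble is the mean of $\cD$ over
$\mfc$. We evaluate it for a family of couplings for which the gaps
between the points range over a simplex (cf.\ \cite{FKl}). Fix an
integer $b\geq1$ and a number $0<\sigma\leq1$, with $\sigma<1$ if
$b=1$. For $N$ coprime to $b$ let
\be
a=m-\sigma/b,\qquad\text{where}\quad 0<m<N,\quad mb\equiv1\pmod N .
\label{coupling}
\ee
The case $b=1$ is the range $0<a<1$, with $\sigma=1-a$. The case
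$\sigma=1$ gives $\alpha\in(2\pi/b)\bZ$, the couplings associated
with the quantized interval exchange maps of \cite{GMO,BS}. From
now on the constants may depend on $b$ and $\sigma$.

\begin{proposition}\label{P:simplex}
If $\lambda$ is uniformly distributed on $\mfc$, then
$\bE\,|\cD(\lambda)-(1-\sigma^2/b)\ln N|\leq C$.
\end{proposition}

\begin{proof}
Since $\cD$ is integrable, we may assume that $N$ is large. Label
the points increasingly, starting from a marked one, with
$\lambda_{k+N}=\lambda_k+2\pi$. The alternation condition says that
\be
\lambda_{k+m-1}<\lambda_k+\alpha<\lambda_{k+m}\qquad(k\in\bZ).
\label{alternation}
\ee
Indeed, it gives such inequalities with some integer in place of
$m$, and summation over a period identifies this integer as
$\lceil a\rceil$. Define positive numbers $y_i$, indexed by
$\bZ/N\bZ$, by
\be
\lambda_{k+m}-\lambda_k-\alpha=\frac{2\pi\sigma}{Nb}\,y_{kb}.
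\label{y}
\ee
Their sum is $N$. Adding $nb$ of these relations and using
$mb\equiv1$, we get
\be
\lambda_{k+n}-\lambda_k=\frac{2\pi n}{N}(1+\delta_{k,n}),\qquad
\delta_{k,n}=\frac{\sigma}{nb}\sum_{i=0}^{nb-1}(y_{kb+i}-1).
\label{delta}
\ee
Conversely, for any positive $y_i$ with sum $N$, formula
(\ref{delta}) defines an increasing sequence that satisfies
(\ref{y}). It also satisfies the first inequality in
(\ref{alternation}), because $y_{kb}$ is one of the terms in the
gap $\lambda_{k+m}-\lambda_{k+m-1}$. The correspondence between the
gaps and $y$ is affine, so $y$ is uniformly distributed on the
simplex. We may thus write $y_i=Y_i/\bar Y$, where the $Y_i$ are
independent exponential variables of mean one and $\bar Y$ is their
average. Then $\bar Y\delta_{k,n}$ is a linear combination of the
$Y_i-1$, with a coefficient vector of Euclidean norm $O(n^{-1/2})$.
Hence
\be
\|\delta_{k,n}\|_6\leq Cn^{-1/2}\qquad(0<n<N).
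\label{moments}
\ee
Note also that $\sum_{k=1}^N\delta_{k,n}=0$.

Write $\ln(2\sin(s/2))=\ln s+\ln(2\pi-s)+g(s)$, where $g$ is smooth
on $[0,2\pi]$. For equidistant points $\cD=\ln N$. Using the
symmetry $n\mapsto N-n$ we therefore have
\be
\cD(\lambda)-\ln N=\frac1N\sum_{k=1}^N\sum_{n=1}^{N-1}
\Big(2\ln(1+\delta_{k,n})+g(\lambda_{k+n}-\lambda_k)
-g\Big(\frac{2\pi n}{N}\Big)\Big).
\ee
Expand in $\delta_{k,n}$. The linear terms cancel on summation over
$k$. By (\ref{moments}), the remainder coming from $g$ has $L^1$
norm $O(\sum_nn/N^2)=O(1)$. For the logarithm we use
\be
|\ln(1+\delta)-\delta+\delta^2/2|\leq
C|\delta|^3\Big(1+\ln^+\frac{1}{1+\delta}\Big)\qquad(\delta>-1).
\ee
The variable $1+\delta_{k,n}$ is a convex combination of $1$ and
the $y_i$. Each $y_i$ has a density bounded by one, and
$t\mapsto(\ln^+(1/t))^2$ is convex. So $\ln^+(1/(1+\delta_{k,n}))$
is bounded in $L^2$, and the cubic remainder has $L^1$ norm
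$O(n^{-3/2})$. Up to an error bounded in $L^1$, we conclude that
$\cD(\lambda)=\ln N-Q$, where
\be
Q=\frac1N\sum_{k,n}\delta_{k,n}^2=\bar Y^{-2}\,Y^TTY .
\ee

Here $T$ is a circulant matrix that annihilates the constant
vectors. Its remaining eigenvalues are
\be
\frac{\sigma^2}{Nb^2}\sum_{n=1}^{N-1}
\frac{\sin^2(\pi\ell nb/N)}{n^2\sin^2(\pi\ell/N)}
\leq\frac1N\sum_{n\geq1}\min\Big(1,\frac{N^2}{\ell^2n^2}\Big)
\leq\frac{C}{|\ell|}\qquad(0<|\ell|\leq N/2).
\ee
Thus the variance of $Y^TTY$ is $O(\tr T^2)=O(1)$. If $n'$ denotes
the residue of $nb$ modulo $N$, then its mean is
\be
\tr T=\sum_{n=1}^{N-1}\frac{\sigma^2}{n^2b^2}\,n'\Big(1-\frac{n'}{N}\Big)
=\frac{\sigma^2}{b}\ln N+O(1).
\ee
Since $\|\bar Y^{-2}-1\|_2=O(N^{-1/2})$, the difference
$Q-(\sigma^2/b)\ln N$ is bounded in $L^1$.
\end{proof}

Combining (\ref{Sq}) with propositions \ref{P:duality} and
\ref{P:simplex}, we obtain the following result.

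\begin{theorem}\label{T:RS}
For the couplings (\ref{coupling}) and uniformly distributed
$q\in\mfc$,
\be
\bE\,\Big|\bar S(q)-\Big(1-\frac{\sigma^2}{b}\Big)\ln N\Big|\leq C .
\ee
Thus the RS ensemble, and also the ensemble with the positions
frozen at a typical point of $\mfc$, has information dimension
$D_1=1-\sigma^2/b$. In particular, $D_1=a(2-a)$ for $0<a<1$, and
$D_1=1-1/b$ for $\sigma=1$.
\end{theorem}

\subsection{The limit of infinitely many particles}

A mean entropy between $0$ and $\ln N$ could also arise from a
mixture of localized and extended states. We show that for $0<a<1$
the infinite system has neither. Let $Y_j$ and $u_j$ $(j\in\bZ)$ be
independent, with $Y_j$ exponential of mean one and $u_j$ uniform
on the unit circle. Put $x_0=0$ and $x_{j+1}-x_j=a+(1-a)Y_j$, and
define
\be
M_{jk}=\frac{a\,u_j(A_j^+A_k^-)^{1/2}}{x_j+a-x_k},\qquad
A_j^\pm=\lim_{R\to\infty}\prod_{0<|n|\leq R}
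\Big(1\pm\frac{a}{x_j-x_{j+n}}\Big).
\label{infinite}
\ee
The products converge almost surely to positive numbers, since
$x_{j+n}-x_j=n+O(|n|^{2/3})$.

\begin{lemma}\label{L:limit}
Almost surely (\ref{infinite}) defines a unitary operator $M$ on
$\ell^2(\bZ)$. Formulae (\ref{Gjj}), (\ref{averaging}) and
(\ref{rho}) hold for $M$, with functions $\Theta_j$ that do not
depend on $u_j$, and
\be
\bE\ln(1-|\Theta_0(z)|^2)=(1-a)^2\ln(1-|z|^2).
\label{exact}
\ee
\end{lemma}

\begin{proof}
For odd $N$ we realize the RS ensemble on the sites $|j|<N/2$ by
means of (\ref{delta}), with $b=1$, with $q$ in place of $\lambda$,
and with the given $Y_j$ and $u_j$. Call this matrix $M_N$, and
extend it by the identity. We have
\be
\frac{A_j}{\sin(\alpha/2)}=\prod_{0<|n|<N/2}
\Big(\cos\frac\alpha2-\sin\frac\alpha2\cot\frac{q_{j+n}-q_j}{2}\Big).
\ee
For fixed $n$ the factor tends to the corresponding factor of
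$A_j^+$. The gaps are at least $\alpha$, so for $|n|\geq2$ its
logarithm is
\be
-\sin\frac\alpha2\cot\frac{\pi n}{N}
+O\big(|\delta_{j,n}|/|n|+n^{-2}\big),
\ee
where $\delta_{j,n}$ is defined for negative $n$ by the first
equation in (\ref{delta}). The leading terms for $\pm n$ cancel. By
(\ref{moments}), the logarithm of the product over $|n|>R$ has
$L^1$ norm $O(R^{-1/2})$. Hence $A_j/\sin(\alpha/2)\to A_j^+$ in
probability, and likewise $B_k/\sin(\alpha/2)\to A_k^-$. So the
entries of $M_N$ converge to those of $M$.

By (\ref{sumrule}) and cyclic symmetry, the positive variables
$NA_j$ and $NB_k$ have mean $\sin\pi a$. Moreover,
\be
\sum_{R<|n|<N/2}V_{j,j+n}^2\leq C\,NA_j\sum_{R<|n|<N/2}
\frac{NB_{j+n}}{n^2}.
\ee
As $R\to\infty$ this tends to zero in probability, uniformly in
$N$, and the columns are treated in the same way. Along a
subsequence, therefore, $M_N\to M$ and $M_N^*\to M^*$ strongly,
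almost surely. Thus $M$ is unitary, the resolvents converge, and
the three formulae pass to the limit.

By (\ref{symmetry}), proposition \ref{P:scale} and cyclic symmetry,
(\ref{exact}) will follow if $K(n)\to(1-a)^2$ for each fixed $n$;
the bound (\ref{Kbound}) justifies the passage to the limit in the
series. By proposition \ref{P:duality} and (\ref{delta}) we can
write
\be
\lambda_k=\lambda_0+\frac{2\pi}{N}\big(k+(1-a)W_k\big),\qquad
W_k=\sum_{i=0}^{k-1}(y_i-1),\qquad\|W_k\|_4=O(\sqrt N).
\ee
Expand $\sum_ke^{\ri n\lambda_k}$ to first order in $W_k$ and sum
by parts. Up to an error bounded in $L^2$, its modulus is
$(1-a+o(1))\,|\sum_ke^{2\pi\ri nk/N}y_k|$. The last sum has second
moment $N^2/(N+1)$, which proves the claim.
\end{proof}

\begin{theorem}\label{T:sc}
For $0<a<1$ the infinite RS matrix (\ref{infinite}) almost surely
has purely singular continuous spectrum.
\end{theorem}

\begin{proof}
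We combine (\ref{exact}) with rank one arguments of the kind
introduced in \cite{SW}. The entries of $G(z)=(1-zM)^{-1}$ are
Cauchy transforms of finite measures. None vanishes identically,
since all entries of $M$ are non-zero. So they have finite non-zero
radial limits almost everywhere. The law of $M$ is invariant under
multiplication by a constant phase, so by Fubini's theorem such
limits exist almost surely along $z=r\uparrow1$. Consider the
events
\be
\Omega_j=\{(1-r^2)\|G(r)e_j\|^2\to0\},\qquad
\Omega_j'=\{\sup_r\|G(r)e_j\|<\infty\}.
\ee
We have $(1-r^2)\|Ge_j\|^2=\rho_j=(1-|\Theta_j|^2)|G_{jj}|^2$. Up
to null sets, then, $\Omega_j$ is the event $|\Theta_j(r)|\to1$,
and $\Omega_j'$ is the event that $(1-|\Theta_j(r)|^2)/(1-r^2)$ is
bounded. Neither depends on $u_j$.

Let $k\neq j$, and let $\tilde G$ be obtained by replacing $u_k$
with an independent copy $\tilde u_k$. The resolvent identity gives
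\be
\tilde Ge_j-Ge_j=(\tilde u_k/u_k-1)\,G_{kj}\,\tilde Ge_k .
\label{resolvent}
\ee
Condition on all variables except $u_k$. If $\Omega_j$ has positive
conditional probability, then with positive probability it holds
for both $G$ and $\tilde G$. By (\ref{resolvent}), $\Omega_k$ then
holds for $\tilde G$. As $\Omega_k$ does not depend on $u_k$, its
conditional probability is one. Hence $\Omega_j\subset\Omega_k$ up
to a null set, and in the same way $\Omega_j'\subset\Omega_k'$. So
$\Omega_0$ and $\Omega_0'$ are invariant under the shift of the
independent sequence $(Y_j,u_j)$, and each has probability $0$ or
$1$.

The ratio $\ln(1-|\Theta_0(r)|^2)/\ln(1-r^2)$ lies in $[0,1]$ and,
by (\ref{exact}), has mean $(1-a)^2\in(0,1)$. As $r\uparrow1$ it
tends to $0$ outside $\Omega_0$ and to $1$ on $\Omega_0'$. By
bounded convergence, $\Omega_0$ has probability one and $\Omega_0'$
has probability zero.

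We use the phase invariance and Fubini's theorem once more. Almost
surely $\rho_0(r\zeta)\to0$ for almost all $\zeta$ on the circle,
so $\mu_0$ has no absolutely continuous part. Also, the set $Z$ of
those $\zeta$ for which $(1-|\Theta_0(r\bar\zeta)|)/(1-r)$ is
bounded is almost surely a Lebesgue null set. It does not depend on
$u_0$, so $\mu_0(Z)=0$ almost surely by (\ref{averaging}). But an
atom of $\mu_0$ of mass $c$ at $\zeta$ gives
$|1-u_0\Theta_0(r\bar\zeta)|\leq(1-r)/c$ by (\ref{Gjj}), and hence
$\zeta\in Z$. Thus $\mu_0$ has no atoms. By shift invariance every
$\mu_j$ is singular continuous.
\end{proof}

We end with what is not proved here. In numerical work, including
\cite{BG}, the positions are frozen at $q_j=2\pi j/N$. Theorem
\ref{T:unitary} gives $D_1+\chi=1$ for this choice as well, but
theorem \ref{T:RS} determines the two numbers only for typical
positions. In the Hermitian case the proof of lemma \ref{L:cov}
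uses the Cauchy law in an essential way, so we have not treated
purely Gaussian or box disorder. We have computed none of the other
multifractal dimensions. Finally, in the $C_n$-type Sutherland Lax
matrix of \cite{Pu} each momentum occurs twice on the diagonal,
with opposite signs. Varying it is then a perturbation of rank two
and of indefinite sign, and it would be interesting to find the
counterpart of theorem \ref{T:disc} in that setting.

\appendix
\section{Trigonometric Cauchy matrices}

For generic $q$ let $\cC$ be the matrix with entries
$\cC_{jk}=1/\sin\frac{q_j+\alpha-q_k}{2}$, and recall (\ref{AB}).
The following facts are standard (cf.\ \cite{Ru95,BGS11}).

\medskip
\noindent\textbf{Lemma A1.}
\emph{We have
\be
\cC\diag(B_k)\,\cC^T\diag(A_j)=1
\label{inverse}
\ee
and
\be
\sum_jA_j=\sum_kB_k=\sin\pi a .
\label{sumrule}
\ee
The products $A_jB_k$ are all positive if and only if $q\in\mfc$.}

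\medskip
\begin{proof}
Comparison of the residues gives the partial fraction expansion
\be
R(t)=\prod_s\frac{\sin\frac{t-q_s-\alpha}{2}}{\sin\frac{t-q_s}{2}}
=c-\sum_kB_k\cot\frac{t-q_k}{2}
\ee
with a constant $c$. Letting $t\to\pm\ri\infty$ we obtain
$\sum_kB_k=\sin\pi a$, and the substitution $q\mapsto-q$ exchanges
the $A_j$ with the $B_j$. For $j\neq l$ the equation
$R(q_j+\alpha)=R(q_l+\alpha)$ reads $\sum_k\cC_{jk}B_k\cC_{lk}=0$.
Moreover, $\sum_k\cC_{jk}^2B_k=2R'(q_j+\alpha)=1/A_j$. This proves
(\ref{inverse}).

If the $B_k$ have a common sign, then $R$ runs monotonically
through all real values between consecutive poles, so its zeros and
poles alternate. Conversely, if they alternate, then $R$ changes
sign exactly once between consecutive poles. All residues then have
the same sign, and by the formula for $1/A_j$ the $A_j$ have the
same sign as the $B_k$.
\end{proof}

\end{document}
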